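\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Pe}{\mathbb{P}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Lh}{\mathcal{L}}
\newcommand{\Mh}{\mathcal{M}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}

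\begin{document}
\title[A uniform Period Conjecture for $1$-motives]{A uniform quantitative Period Conjecture\\ for $1$-motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Huber and W\"ustholz proved that bilinearity and functoriality account for every linear relation between periods of $1$-motives over $\Qbar$. We prove a quantitative version which is uniform in the motive. Let $M$ be a $1$-motive of rank $n$ varying in an algebraic family, and let $\Theta$ be essentially the product of its logarithmic height and the degree of its field of definition.
\begin{enumerate}
\item A linear combination of periods of $M$, with data of logarithmic size $b$, either vanishes for motivic reasons or has absolute value at least $\exp(-c\,\Theta^{20n^2+40}\,b)$.
\item All relations come from one submotive of $M^n$ of volume at most $c\,\Theta^{20n^2+11}$. The order $n^2$ of this exponent is optimal.
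\item We deduce polynomial isogeny estimates for $1$-motives.
\item We deduce the Period Conjecture for $1$-motives over an explicit algebraically closed field with the cardinality of the continuum.
\end{enumerate}
\end{abstract}
\maketitle

\section*{Prologue}

The linear relations between integrals of algebraic $1$-forms are known. Building on Baker's theorem and on the Analytic Subgroup Theorem \cite{Wu}, Huber and W\"ustholz \cite{HW} proved Kontsevich's Period Conjecture for $1$-motives. Huber and Kalck \cite{HK} then completed the dimension formulas, and Sert\"oz, Ouaknine and Worrell \cite{SOW} gave an algorithm which computes the relations. In December 2026, OpenAI announced theorems on \emph{algebraic} relations between periods which cover $1$-motives \cite{OA}. We know these through the account in \cite{Li}, where the statements are qualitative, and we make no use of them.

Two quantitative questions remain. How small can a non-zero $1$-period be? How complicated can the explanation of a relation be?

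\subsection*{Lower Bounds}
For a \emph{fixed} commutative algebraic group, lower bounds for linear forms in logarithms are due to Philippon and Waldschmidt \cite{PW}, Hirata-Kohno \cite{Hi} and Gaudron \cite{Ga1}. Gaudron's bound is linear in the logarithmic height of the form. The dependence on the group is not controlled in these papers; see the discussion in \cite[\S1.1]{SOW}. It is controlled for tori and for forms of the first kind on abelian varieties \cite{DH,Ga2,BG}. This leaves out integrals of the second and third kind on a varying curve.

\subsection*{Isogeny Estimates}
For abelian varieties, the second question is answered by the period theorem and the isogeny estimates of Masser and W\"ustholz \cite{MW}, sharpened by Gaudron and R\'emond \cite{GR}. An extension to Hodge tensors on abelian varieties appears in \cite{LI}. Relations between points were bounded in \cite{LP,Ma}. Huber and W\"ustholz ask in the Prologue of \cite{HW} for lower bounds and isogeny estimates for $1$-motives. The present paper supplies both.

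\subsection*{Outlook}
We treat linear relations only. The analogous lower bound for polynomials in $1$-periods would be a quantitative form of Grothendieck's conjecture, and we have not been able to prove it. The exponents in the bounds above are explicit, but we do not compute the constants $c$.

\section{Introduction}

Number fields are subfields of $\C$, and $h$ is the absolute logarithmic Weil height. For a $1$-motive $M=[L\to G]$ with abelian part $A$, let $M^\natural$ be the group part of its universal vector extension. Let $\Lambda$ be its integral singular realisation and put $V=V(M)=\Lambda_\Q$. The \emph{rank} of $M$ is $\dim V$. We identify $V_\C$ with $\Lie(M^\natural)_\C$; see \cite[\S10]{De} or \cite[Chapter~8]{HW}. A \emph{form} on $M$ is an invariant differential $\omega$ on $M^\natural$, and its periods are the numbers $\int_u\omega=\omega(u)$ for $u\in\Lambda$.

\begin{defn}
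Let $S\subset\A^m$ be a closed subvariety over a number field $k_0$. A \emph{family} $\Mh$ of $1$-motives of rank $n=r+2g+t$ over $S$ consists of
\begin{itemize}
\item an abelian scheme of relative dimension $g$ with a symmetric ample line bundle $\Lh$;
\item an extension $\mathcal G$ of it by $\Gm^t$ and a homomorphism $\Z^r\to\mathcal G(S)$;
\item a basis $\omega_1,\dots,\omega_n$ of the invariant differentials on $\Mh^\natural$.
\end{itemize}
\end{defn}

Throughout, $K\supset k_0$ is a number field of degree $d$ over $\Q$, the motive $M$ is the fibre at a point $s\in S(K)$, and
\[ \Theta=d\,(2+h(s)). \]
The height of a form is the affine height of its coordinates in the basis $\omega_j$. The letter $c$ denotes positive constants which depend only on the family and may change from line to line. The same convention applies to $O(\cdot)$.

The $1$-motives of rank $n$ with principally polarised abelian part are the fibres of finitely many families, obtained from Poincar\'e torsors over moduli spaces of abelian varieties. Once these are fixed, $c$ depends only on $n$, and $h(s)$ is the height of the moduli point. Through generalised Jacobians, our results also apply to integrals of all three kinds on families of curves.

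\subsection{Approximate Relations}
Our main theorem says that an approximate relation is already an exact and motivic one.

\begin{thm}[Quantitative Period Conjecture]\label{thm:main}
Let $\sigma_1,\dots,\sigma_n\in\Lambda$, and let $\eta_1,\dots,\eta_n$ be forms on $M$ defined over $K$. Let $b\geq1$ satisfy $h(\eta_i)\leq b$ and $|\int_{\sigma_i}\omega_j|\leq e^b$ for all $i,j$. If
\[ \Bigl|\sum_{i=1}^n\int_{\sigma_i}\eta_i\Bigr|\leq\exp\bigl(-c\,\Theta^{20n^2+40}\,b\bigr), \]
then the sum is zero, and this relation is a consequence of bilinearity and functoriality.
\end{thm}

By bilinearity, every linear combination of periods of $M$ can be written with $n$ terms. The Period Conjecture of \cite{HW} is the special case in which the sum is assumed to vanish. Linearity in $b$ is best possible by Dirichlet's approximation theorem. We do not claim that the exponent of $\Theta$ is optimal here.

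\subsection{The Size of Relations}
The space $V_\C$ carries a natural Hodge norm $\|\cdot\|$, recalled in Section~\ref{ss:norm}. The \emph{volume} of a submotive $M_1\subset M$ is
\[ \vol(M_1)=\|\lambda_1\wedge\dots\wedge\lambda_k\|, \]
where the $\lambda_i$ form a basis of $\Lambda\cap V(M_1)$. For an abelian subvariety $B$ it is $\deg_\Lh(B)/(\dim B)!$. We show in Proposition~\ref{prop:basis} that $\Lambda$ has a basis $\gamma_1,\dots,\gamma_n$ which is \emph{reduced}, meaning that
\begin{equation}\label{eq:reduced}
(c\Theta)^{-1}\max|z_i|\leq\Bigl\|\sum z_i\gamma_i\Bigr\|\leq c\Theta\max|z_i|\qquad(z_i\in\C).
\end{equation}

\begin{thm}\label{thm:size}
Let $\gamma=(\gamma_1,\dots,\gamma_n)$ be a reduced basis, and let $M_\gamma\subset M^n$ be the smallest submotive with $\gamma\in V(M_\gamma)$. The relations $\sum\int_{\gamma_i}\eta_i=0$ are given exactly by the forms $(\eta_i)$ on $M^n/M_\gamma$. Moreover:
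\begin{enumerate}
\item We have $\vol(M_\gamma)\leq c\,\Theta^{20n^2+11}$.
\item The space of relations has a basis defined over $K(A[3])$ of height at most $c\,\Theta^\kappa$, where $\kappa$ depends only on $n$.
\end{enumerate}
\end{thm}

The description of the relations is a reformulation of \cite{HW}; the bounds are new. For even $n$, the exponent in (1) cannot be less than $n^2/4-1$; see Example~\ref{ex:optimal}.

\subsection{Two Applications}
The \emph{degree} of an isogeny of $1$-motives is the order of its cokernel on integral singular realisations.

\begin{cor}[Isogeny estimate]\label{cor:isog}
Let $M,M'$ be the fibres at $s,s'\in S(K)$, and put $\Theta=d(2+h(s)+h(s'))$. In reduced bases, $\Hom_\Qbar(M,M')$ is generated by matrices with entries at most $c\,\Theta^{95n^4}$. If $M$ and $M'$ are isogenous over $\Qbar$, there is an isogeny of degree at most $c\,\Theta^{95n^5}$.
\end{cor}

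Because the motive is allowed to vary, we can also pass to transcendental limits. For $0<\rho<1$ put
\[ \theta_\rho=\sum_{i\geq1}2^{-\lfloor i^\rho\rfloor2^{i!}}. \]

\begin{cor}\label{cor:field}
The $\theta_\rho$ are algebraically independent. Let $k\subset\C$ be the algebraic closure of the field which they generate. Then every $k$-linear relation between periods of $1$-motives over $k$ is a consequence of bilinearity and functoriality.
\end{cor}

\subsection{Method of Proof}
Everything rests on a uniform version of the Subgroup Theorem for $1$-motives of \cite{HW}.

\begin{thm}[Uniform Subgroup Theorem]\label{thm:sub}
Let $u\in\Lambda$, let $\omega$ be a form on $M$ defined over $K$, and let $b\geq\max(1,h(\omega))$. If
\[ |\omega(u)|\leq\exp\bigl(-c\,(\Theta+\|u\|)^{20n+39}\,b\bigr), \]
then there is a submotive $M_1\subset M$ over $\Qbar$ such that
\[ u\in V(M_1),\qquad\omega|_{V(M_1)}=0,\qquad\vol(M_1)\leq c\,(\Theta+\|u\|)^{20n+11}. \]
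\end{thm}

We use Baker's method with Philippon's zero estimate \cite{Ph}. From \cite{PW} we take the idea of choosing an obstructing subgroup in advance, and that of lowering the multiplicity along $u$. The additional factor $\Ga$ comes from \cite{Hi}. Expanding in algebraic local parameters is Chudnovsky's device, as developed in \cite{DH,Ga1}.

Two further points give the uniformity. First, we estimate the exponential map of $M^\natural$ in terms of the mixed Hodge norm, with an error polynomial in $\Theta$. Second, the bound for $\vol(M_1)$ does not involve $b$. We may therefore apply it to relations about whose height nothing is known.

\subsection{Structure of the Paper}
Section~\ref{sec:fam} contains the estimates in families. Theorem~\ref{thm:sub} is proved in Section~\ref{sec:sub}. Section~\ref{sec:rel} deduces Theorems~\ref{thm:main} and~\ref{thm:size}, and Section~\ref{sec:app} the two corollaries.

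\section{Estimates in Families}\label{sec:fam}

By Noetherian induction, it suffices to prove the bounds of the Introduction over some non-empty principal open subset of $S$. Embedding such a subset in $\A^{m+1}$ changes $\Theta$ by a bounded factor. We may thus assume that $S$ is smooth and irreducible, and spread out any finite amount of data from the generic point. We write $|\cdot|$ for maximum norms and note that $\log^+|s|\leq\Theta$.

\subsection{The Hodge Norm}\label{ss:norm}
The graded pieces of $\Lambda$ for the weight filtration $W$ are $\Z^r$, $H_1(A,\Z)$ and $(2\pi i\Z)^t$. We declare the standard bases of the outer two to be orthonormal, and use the real part of the Hermitian Riemann form of $\Lh$ on the middle one. Deligne's functorial splitting \cite[(2.13)]{CKS}
\[ V_\C=I^{0,0}\oplus I^{0,-1}\oplus I^{-1,0}\oplus I^{-1,-1} \]
identifies $V_\C$ with $\gr^WV_\C$. This defines the Hermitian norm $\|\cdot\|$, for which the four summands are orthogonal. The components of $z$ are written $z^{p,q}$.

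The Lie algebra of the vector part of $M^\natural$ is $F^0=I^{0,0}\oplus I^{0,-1}$, and that of the torus is $I^{-1,-1}=\C^t$. Complex conjugation exchanges $I^{0,-1}$ and $I^{-1,0}$ and preserves $I^{0,0}\oplus I^{-1,-1}$. By functoriality, $\vol(M_1)$ is the product of the covolumes of the graded pieces of $\Lambda\cap V(M_1)$. In particular $\vol(M)\geq1$.

\subsection{The Compactification}
The group $M^\natural$ is an extension of $A$ by $\Gm^t\times\Ga^{g+r}$. Following Serre \cite{Se}, let $X\to A$ be the associated bundle with fibre $(\Pe^1)^{t+g+r}$. Its boundary is $Z=Z_m+Z_a$, where $Z_m$ comes from the multiplicative factors and $Z_a$ from the additive ones. The action of $M^\natural$ on itself and the map $[2]$ extend to $X$. Translations preserve $Z_m$ and $Z_a$, and
\begin{equation}\label{eq:two}
[2]^*\Lh\cong\Lh^{\otimes4},\qquad[2]^*Z_m=2Z_m,\qquad[2]^*Z_a=Z_a.
\end{equation}
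We carry out this construction over $S$. For suitable $a,a'\geq1$ the bundle $\Lh^{\otimes a}(a'Z)$ embeds $X$ in $\Pe^N$. After shrinking $S$, we may assume:
\begin{itemize}
\item the origin is $(1:0:\dots:0)$, and $y_i=X_i/X_0$ for $1\leq i\leq n$ are local parameters there;
\item the addition of $M^\natural$ is given everywhere by one of finitely many systems of bihomogeneous polynomials over $\Oh(S)$.
\end{itemize}

We equip a line bundle on the total space with a metric and a height by writing it as a quotient of two globally generated bundles and choosing generators. On the fibre over $s$, other choices change the logarithm of the metric and the height by $O(\Theta)$, and a fixed global section has norm at most $e^{c\Theta}$. Indeed, a section of a globally generated bundle satisfies a homogeneous equation of integral dependence over the $\Oh(S)$-algebra generated by the chosen generators.

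We use Tate's argument in the following form. If a bounded function on a group satisfies $f(2x)=qf(x)+O(\Theta)$ with $q\geq2$, then $f=O(\Theta)$. Heights of points of $M^\natural$ refer to $\Pe^N$.

\begin{lemma}\label{lem:heights}
We have $h(\exp z)\leq c\Theta(1+\|z\|)^2$ for $z\in\Lambda$, and $h(x)\leq h(2x)+c\Theta$ for $x\in M^\natural(\Qbar)$.
\end{lemma}
\begin{proof}
We have $h=ah_\Lh+a'h_Z+O(\Theta)$. Write $\exp z=\sum l_ip_i$, where $l\in\Z^r$ is the image of $z$ and the $p_i$ are the structural sections of $\Mh^\natural$. By Tate's argument, $h_\Lh$ differs from the N\'eron--Tate height by $O(\Theta)$. The latter is a non-negative quadratic form, with value $O(\Theta)$ at each $p_i$. Translation by $p_i$ preserves $Z$, so it changes $h_Z$ by $O(\Theta)$. This proves the first claim. The second follows from \eqref{eq:two}, because $h_\Lh$ and $h_{Z_m}$ are at least $-c\Theta$ on $M^\natural$.
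\end{proof}

\subsection{Expansions at the Origin}
Expand $X_i/X_0=f_i(y)$ and $\omega_j=\sum_ia_{ij}(y)\,dy_i$ at the origin. For a place $v$ of $K$, the coefficient of $y^\mu$ in each of these series has absolute value at most
\begin{equation}\label{eq:eis}
e^{(|\mu|+1)\epsilon_v},\qquad\epsilon_v=c_v+c\log^+|s|_v.
\end{equation}
Here $|\mu|=\sum\mu_i$. The numbers $c_v\geq0$ depend only on the family and on the place of $\Q$ below $v$. Almost all of them vanish, and we take $c_\infty\geq1$.

This is Eisenstein's theorem with parameters. As $y$ is \'etale at the origin, our series without their constant terms are among the coordinates of the solution $w(y)$ of a system $w=\Pi(y,w)$. The polynomials $\Pi$ are defined over $\Oh(S)$, with $\Pi(0,0)=0$ and $\partial_w\Pi(0,0)=0$. The method of majorants gives \eqref{eq:eis}.

Let $z(y)\in V_\C$ be the local logarithm, so that $z(0)=0$ and $\exp z(y)=(f_0(y):\dots:f_N(y))$. Then $\omega_j(z(y))$ is the primitive of $\omega_j$. Its coefficient of $y^\mu$ is $|\mu|^{-1}$ times a sum of coefficients of order $|\mu|-1$ of the $a_{ij}$. Put $|z|_\dR=\max_j|\omega_j(z)|$. At the given complex place $\epsilon_v=O(\Theta)$, so
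\begin{equation}\label{eq:local}
|z(y)|_\dR\leq e^{c\Theta}|y|\qquad\text{for }|y|\leq e^{-c\Theta}.
\end{equation}

\begin{lemma}\label{lem:jets}
Let $x\in M^\natural(K)$. There are homogeneous coordinates $\psi(y)\in K[[y]]^{N+1}$ of $x+\exp z(y)$, convergent near $0$ and with $|\psi(0)|=1$, which have the following property. Let $1\leq D_0\leq D\leq T$. Let $P\in\Z[Y,X_0,\dots,X_N]$ be non-zero, of degree at most $D_0$ in $Y$ and homogeneous of degree $D$ in the $X_i$. Let $\omega$ be a form over $K$. Then every coefficient of order at most $T$ of $P(\omega(z(y)),\psi(y))$ has height at most
\[ \log|P|+c\bigl(D_0h(\omega)+Dh(x)+T\Theta+T\log D_0\bigr). \]
\end{lemma}
\begin{proof}
Normalise one coordinate of $x$ to be $1$. Take an addition law $\mathbf A$ valid at $(x,0)$, let $\alpha$ be a coordinate of $\mathbf A(x,f(0))$ of largest modulus, and put $\psi=\mathbf A(x,f(y))/\alpha$. Then $h(\alpha)\leq c(h(x)+\Theta)$. By \eqref{eq:eis}, the coefficient of $y^\mu$ in $\alpha\psi$ has $v$-adic absolute value at most $|x|_v^c\,e^{c(|\mu|+1)\epsilon_v}$. The coefficient of $y^\mu$ in $\omega(z(y))$ is $|\mu|^{-1}$ times a number of absolute value at most $|\omega|_v\,e^{c|\mu|\epsilon_v}$.

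The coefficient in question is a sum of at most $e^{cT}$ terms, each of them a coefficient of $P$ times a product of such numbers. The denominators $|\mu|$ in one term are integers $i_1\geq\dots\geq i_k$ with $k\leq D_0$ and with sum at most $T$. Hence $i_j\leq T/j$, and their product divides
\[ \prod_{j=1}^{D_0}\operatorname{lcm}(1,\dots,\lfloor T/j\rfloor)\leq e^{2T(1+\log D_0)}. \]
Summing over $v$ gives the claim.
\end{proof}

\subsection{The Exponential Map}

\begin{prop}\label{prop:exp}\leavevmode
\begin{enumerate}
\item For $z\in V_\C$ we have $e^{-c\Theta}\|z\|\leq|z|_\dR\leq e^{c\Theta}\|z\|$.
\item The exponential map has a holomorphic lift $\vartheta:V_\C\to\C^{N+1}\smallsetminus\{0\}$ with
\[ \bigl|\log|\vartheta(z)|\bigr|\leq c(\|z\|^2+\Theta^2). \]
\end{enumerate}
\end{prop}
\begin{proof}
Let $1_Z$, $1_{Z_m}$, $1_{Z_a}$ be the canonical sections, and put
\[ \ell_m(z)=-\log\|1_{Z_m}(\exp z)\|,\qquad\ell_a(z)=-\log\|1_{Z_a}(\exp z)\|. \]
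Both functions are at least $-c\Theta$.

\emph{The torus.} Write $z^{-1,-1}=(z_1,\dots,z_t)$ and $p(z)=\sum|\operatorname{Re}z_j|$. Modulo $F^0$, the vector $z-z^{-1,-1}$ is congruent to $z^{-1,0}+\overline{z^{-1,0}}\in W_{-1}V_\R$. The group $\exp(W_{-1}V_\R)$ is compact and preserves $Z_m$. Hence $\ell_m-p$ is bounded for fixed $s$. By \eqref{eq:two} and Tate's argument,
\begin{equation}\label{eq:torus}
\ell_m(z)=p(z)+O(\Theta).
\end{equation}

\emph{The abelian part.} In the same way, our metric on $\Lh$ differs by a factor $e^{O(\Theta)}$ from the metric with invariant curvature for which the isomorphism in \eqref{eq:two} is an isometry. By the Appell--Humbert theorem, $\exp^*\Lh$ has a nowhere vanishing holomorphic section $\theta$ with $-\log\|\theta(z)\|=\pi\|z^{-1,0}\|^2+O(\Theta)$. Put $\vartheta_i=X_i/(\theta^a1_Z^{a'})$. Then
\begin{equation}\label{eq:theta}
\log|\vartheta(z)|=a\pi\|z^{-1,0}\|^2+a'\ell_m(z)+a'\ell_a(z)+O(\Theta).
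\end{equation}

\emph{Near the origin.} The matrix $(a_{ij}(0))$ is invertible over $\Oh(S)$. By \eqref{eq:eis} and the inverse function theorem, for each large constant $c_1$ the image under $z(\cdot)$ of $\{|y|\leq e^{-c_1\Theta}\}$ contains a ball $\mathcal B=\{|z|_\dR\leq e^{-c\Theta}\}$. Fix a homogeneous polynomial over $\Oh(S)$ which vanishes on $Z$ and has value $1$ at $(1,0,\dots,0)$. For $c_1$ large, its value at $f(y)$ has modulus at least $1/2$, and $|f(y)|=1$. So on $\mathcal B$ we have $\ell_m,\ell_a=O(\Theta)$ and $|\vartheta|=|\vartheta_0|$.

By \eqref{eq:torus}, applied to $z$ and $iz$, we get $\|z^{-1,-1}\|=O(\Theta)$ on $\mathcal B$. The function $\log|\vartheta_0|$ is pluriharmonic on $\mathcal B$. Averaging \eqref{eq:theta} over the circle $\{\zeta z:|\zeta|=1\}$ therefore gives $\|z^{-1,0}\|^2=O(\Theta)$. The projection $V_\C\to\C^r$ is given in the coordinates $\omega_j$ by a matrix over $\Oh(S)$, which bounds $z^{0,0}$. For real $z$ we have $\|z^{0,-1}\|=\|z^{-1,0}\|$. By homogeneity,
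\begin{equation}\label{eq:real}
\|z\|\leq e^{c\Theta}|z|_\dR\qquad(z\in V_\R).
\end{equation}

\emph{Proof of (1).} The lattices $\Lambda$ are horizontal for the algebraic Gauss--Manin connection on $\Lie(\Mh^\natural)$; see \cite{AB}. This connection is regular, being an iterated extension of trivial connections and that of the abelian scheme. Its horizontal sections and those of its dual thus have moderate growth \cite[II.4]{De2}. Cover $S(\C)$ by finitely many sectors in a normal crossings compactification. We obtain for each $s$ a basis $\delta_1,\dots,\delta_n$ of $\Lambda$ whose period matrix and its inverse have entries at most $(2+|s|)^c$. By \eqref{eq:real} we have $\|\delta_i\|\leq e^{c\Theta}$, while $\|\delta_1\wedge\dots\wedge\delta_n\|\geq1$. By Cramer's rule, both norms in (1) agree with the maximum norm in this basis up to a factor $e^{O(\Theta)}$.

\emph{Proof of (2).} By (1), we have $2^{-k}z\in\mathcal B$ for some $k=O(\Theta+\log^+\|z\|)$. By \eqref{eq:two}, we have $\ell_a(2z)=\ell_a(z)+O(\Theta)$. Hence $\ell_a(z)=O(\Theta^2+\Theta\log^+\|z\|)$. Insert this and \eqref{eq:torus} into \eqref{eq:theta}.
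\end{proof}

\subsection{Reduced Bases}

\begin{prop}\label{prop:basis}
The lattice $\Lambda$ has a basis satisfying \eqref{eq:reduced}.
\end{prop}
\begin{proof}
Masser's matrix lemma, in the form \cite[Th\'eor\`eme~1.1]{GR}, gives
\[ \|\lambda\|^{-2}\leq c\,d\max(1,h_F(A))\qquad(0\neq\lambda\in H_1(A,\Z)). \]
The stable Faltings height satisfies $h_F(A)\leq c(1+h(s))$ by its comparison with the height on the moduli space \cite[\S3]{Fa}. So the first minimum of $H_1(A,\Z)$ is at least $(c\Theta)^{-1/2}$. Through the polarisation, the dual lattice is isometric to a lattice containing $H_1(A,\Z)$ with bounded index. By transference, the last minimum is $O(\Theta^{1/2})$. In orthonormal coordinates, a Minkowski-reduced basis thus has a matrix $B$ with $B^{\pm1}=O(\Theta^{1/2})$.

Lift this basis and the standard basis of $\Z^r$ to $\Lambda$. Subtracting elements of $W_{-1}\Lambda$, we arrange that the lifts from $\Z^r$ have weight $-1$ components in the parallelotope spanned by $B$. Subtracting elements of $W_{-2}\Lambda$, we arrange that $|\operatorname{Im}z_j|\leq\pi$ for all lifts $z$. For the lifts from $H_1(A,\Z)$ we have $p(z)=0$. For the others, $\exp z$ is one of the sections $p_i$, which avoid $Z$, so $p(z)=O(\Theta)$ by \eqref{eq:torus}. Together with the standard basis of $W_{-2}\Lambda$ we obtain a basis with matrix
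\[ \begin{pmatrix}1&O(1)&O(\Theta)\\0&B&B\cdot O(1)\\0&0&1\end{pmatrix}. \]
This matrix and its inverse are $O(\Theta)$.
\end{proof}

\subsection{Degrees and Volumes}
For a fixed group, comparisons of the following kind are due to Bertrand and Philippon \cite{BP}.

\begin{lemma}\label{lem:deg}
Let $H\subset M^\natural_\C$ be a connected algebraic subgroup with image $G'$ in $G_\C$. The degree of its closure $\bar H\subset\Pe^N$ satisfies
\[ c^{-1}\vol(G')\leq\deg H\leq c\vol(G'). \]
\end{lemma}
\begin{proof}
Let $B$ be the image of $H$ in $A$, of dimension $\beta$. The kernel of $H\to B$ is a product $H_m\times H_a$, with $H_m\subset\Gm^t$ of dimension $t'$ and $H_a$ a vector group. Expand $\deg H$ in the intersection numbers $\Lh^iZ_m^jZ_a^k\cdot\bar H$. The map $[2]$ has degree $2^{2\beta+t'}$ on $\bar H$. By \eqref{eq:two}, such a number vanishes unless $2i+j=2\beta+t'$. It also vanishes if $i>\beta$ or $i+j>\beta+t'$, because $\Lh$ comes from $A$ and $Z_m$ from the compactification of $G$. Only the term with $(i,j)=(\beta,t')$ remains. It equals
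\[ \deg_\Lh(B)\cdot(Z_m^{t'}\cdot\bar H_m)\cdot(Z_a^k\cdot\bar H_a). \]
The first factor is $\beta!$ times the covolume of $H_1(B,\Z)$. The second is $2^{t'}t'!\,|\pi_0(H_m)|$ times the sum of the absolute values of the Pl\"ucker coordinates of $H_1(H_m^0,\Z)$. The third lies between $1$ and $c$. Finally, the graded pieces of $H_1(G',\Z)$ are $H_1(H_m^0,\Z)$ and a subgroup of index $|\pi_0(H_m)|$ in $H_1(B,\Z)$.
\end{proof}

\section{The Uniform Subgroup Theorem}\label{sec:sub}

In this section we prove Theorem~\ref{thm:sub}. We may assume $u\neq0$. Let $C\geq1$ be large in terms of the family. Within the proof, the constants $c$ do not depend on $C$. Put
\begin{gather*}
Q=\lceil C(\Theta+\|u\|)\rceil,\qquad E=Q^{20n+10},\qquad D=\lceil b\rceil E,\\
T=Q^{20}D,\qquad T_0=T/Q^3,\qquad J=Q^9,\qquad J_0=J/Q^3,\\
U=T_0J_0=TQ^3,\qquad R=10(n+1)J.
\end{gather*}
As $TR\leq cQ^{20n+39}b$, we may take the hypothesis in the form
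\begin{equation}\label{eq:small}
|\omega(u)|\leq e^{-8TR}.
\end{equation}

\subsection{Obstructions}
We work on $\Ga\times M^\natural\subset\Pe^1\times X$. Let $\Gamma=\{(\omega(w),w):w\in V_\C\}$ be the graph of $\omega$ in its Lie algebra. Put
\[ x_j=\exp(ju)\in M^\natural(K),\qquad\Sigma=\{(0,x_j):0\leq j<J\}. \]
Let $\mathcal P(D_0)$ be the space of complex polynomials of degree at most $D_0$ in $Y$ and homogeneous of degree $D$ in $X_0,\dots,X_n$. No non-zero element vanishes on $\Ga\times M^\natural$, since the $y_i$ are local parameters. For $P\in\mathcal P(D_0)$ put
\[ P_j(w)=P\bigl(\omega(w),\vartheta(ju+w)\bigr). \]

Philippon's zero estimate \cite[Th\'eor\`eme~2.1]{Ph} gives the following. Let $D_0\geq1$ and $P\neq0$, and suppose that $P_j$ vanishes to order at least $T$ at $0$ for $0\leq j<(n+1)J$. Then there is a connected algebraic subgroup $H\subsetneq(\Ga\times M^\natural)_\C$ with
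\begin{equation}\label{eq:obs}
T^{\dim\Gamma/(\Gamma\cap\Lie H)}\cdot|\Sigma/H|\cdot\deg_{D_0,D}H\leq c_0D_0D^n.
\end{equation}
Here $|\Sigma/H|$ is the number of classes of $\Sigma$ modulo $H$, and $\deg_{D_0,D}$ is the degree for $\Oh(D_0,D)$. The constant $c_0\geq1$ depends only on $n$, $\deg X$ and the degrees of the addition laws, hence only on the family.

We call a proper connected subgroup satisfying \eqref{eq:obs} an \emph{obstruction of level $D_0$}. The trivial subgroup is an obstruction of level $E$. Let $D_1\leq E$ be the least positive integer which is the level of an obstruction. Fix such an obstruction $H$, of dimension $k\leq n$. Let $H'$ and $G'$ be its images in $M^\natural$ and $G$, and put $\Lambda'=H_1(G',\Z)$. This is a saturated sublattice of $W_{-1}\Lambda$. As a semi-abelian subvariety, $G'$ is defined over $\Qbar$.

\begin{lemma}\label{lem:obs}
We have $0\times\Lambda'\subset\Lie H\subset\Gamma$ and
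\begin{equation}\label{eq:obs2}
Q^{20(n-k)}\,|\Sigma/H|\,\deg H'\leq c_0D_1.
\end{equation}
In particular $\omega(\Lambda')=0$ and $\vol(G')\leq cE$.
\end{lemma}
\begin{proof}
Since $D_1\leq D$, we have $\deg_{D_1,D}H\geq D_1D^{k-1}$. If $\Lie H\not\subset\Gamma$, then \eqref{eq:obs} gives $(T/D)^{n+1-k}\leq c_0$, which is false. So $\Lie H\subset\Gamma$. Then $H\cap\Ga$ is finite, hence trivial, and $\deg_{D_1,D}H\geq D^k\deg H'$. This gives \eqref{eq:obs2}, and Lemma~\ref{lem:deg} bounds the volume. The kernel of $H\to G'$ is a vector group, so the period lattice of $H$ is $0\times\Lambda'$.
\end{proof}

Suppose that $(0,u)\in\Lie H$. Then $\omega(u)=0$, and the image of $u$ in $\Lie(G)_\C$ lies in $\Lie(G')_\C$. If $l\in\Z^r$ is the image of $u$, then $M_1=[\Z l\to G']$ is a submotive with $V(M_1)=\Lambda'_\Q+\Q u$. The form $\omega$ vanishes on it, and $\vol(M_1)\leq cEQ$. This is the assertion of the theorem.

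\emph{From now on we assume that $(0,u)\notin\Lie H$, and derive a contradiction.}

\begin{lemma}\label{lem:phi}
There is a linear form $\phi$ on $V_\C$ with $\phi(u)=1$ and $\|\phi\|\leq Q^c$ such that
\[ \text{\textup{(A)}}\quad|\Sigma/H|=J\qquad\text{or}\qquad\text{\textup{(B)}}\quad\phi(\Lie H')=0. \]
\end{lemma}
\begin{proof}
If (A) holds, it suffices to note that $\|u\|\geq(c\Theta)^{-1}$ by \eqref{eq:reduced}. Otherwise there are $0<j<J$ and $\lambda\in W_{-1}\Lambda$ with $(0,ju-\lambda)\in\Lie H$. By our assumption, $\lambda\notin\Lambda'$. The exterior product of $\lambda$ with a basis of $\Lambda'$ is non-zero and integral. By \eqref{eq:reduced},
\[ \dist(\lambda,\Lambda'_\C)\geq(c\Theta)^{-n}/\vol(G')\geq Q^{-c}. \]
We have $\Lie H'\subset\Lambda'_\C+F^0$, and $\Lambda'_\C$ is the sum of its intersections with the $I^{p,q}$. Moreover $\lambda^{0,0}=0$, and $\lambda^{0,-1}$ is conjugate to $\lambda^{-1,0}$. Hence
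\[ j\dist(u,\Lie H')=\dist(\lambda,\Lie H')\geq\dist(\lambda,\Lambda'_\C+F^0)\geq2^{-1/2}\dist(\lambda,\Lambda'_\C). \]
This gives a form $\phi$ satisfying (B).
\end{proof}

In case (B) we have $k<n$. In both cases \eqref{eq:obs2} shows that $D_1\geq2$. We put $D_0=D_1-1$ and shall produce an obstruction of level $D_0$.

\subsection{The Auxiliary Polynomial}
Write $w=\zeta u+z$ with $z\in\ker\phi$. Let $\mathcal P'\subset\mathcal P(D_0)$ be the subspace defined by
\begin{equation}\label{eq:cond}
P_j(\zeta u+z)\in(\zeta^{T_0})+(z)^T\qquad(0\leq j<J_0).
\end{equation}
Here $(z)$ is the ideal generated by the coordinates of $z$. Put $\nu=\dim\mathcal P(D_0)\geq D_1D^n/n!$.

\begin{lemma}\label{lem:rank}
The codimension $\varrho$ of $\mathcal P'$ is at most $cQ^{-3}\nu$.
\end{lemma}
\begin{proof}
Choose $\partial_1,\dots,\partial_{n-k}\in\Gamma$ spanning a complement of $\Lie H$. They extend to commuting vector fields on $\Pe^1\times X$. Let $\mathcal H$ be the closure of a coset of $H$, and let $I\subset\mathbb N^{n-k}$ be a finite set which is stable under lowering of indices. We count the conditions $\partial^\mu P|_{\mathcal H}=0$ for $\mu\in I$, where derivatives are taken in local trivialisations of $\Oh(D_0,D)$.

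If the conditions hold for all indices below $\mu$, then by Leibniz's rule $\partial^\mu P|_{\mathcal H}$ is a well-defined global section of $\Oh(D_0,D)$ on $\mathcal H$. A very ample bundle of degree $\delta$ on an integral projective variety of dimension $k$ has at most $\delta+k$ independent sections. So there are at most $(k+1)|I|\deg_{D_1,D}H$ independent conditions for each coset.

In case (A), take $I=\{|\mu|<2T\}$ and the cosets of the first $J_0$ points of $\Sigma$. In case (B), let $\partial_1$ lie over $u$ and the other $\partial_i$ over $\ker\phi$. Take $I=\{\mu_1<T_0,\ \mu_2+\dots+\mu_{n-k}<T\}$ and all cosets meeting $\Sigma$. In both cases these conditions imply \eqref{eq:cond}, and their rank is at most
\[ cQ^{-3}\,T^{n-k}\,|\Sigma/H|\,\deg_{D_1,D}H\leq cQ^{-3}D_1D^n. \qedhere \]
\end{proof}

At least $e^{TQ\nu}$ polynomials in $\mathcal P(D_0)$ have integer coefficients in $[0,e^{TQ}]$. Their projections to the orthogonal complement of $\mathcal P'$ lie in a ball of radius $\sqrt\nu\,e^{TQ}$ in $\C^\varrho$. This ball is covered by at most $e^{4\varrho U}$ sets of diameter $e^{-U}$. By Lemma~\ref{lem:rank}, $4\varrho U\leq cT\nu<TQ\nu$. The box principle gives a non-zero $P$ with integer coefficients such that
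\[ |P|\leq e^{TQ},\qquad P=P'+P'',\qquad P'\in\mathcal P',\qquad|P''|\leq e^{-U}. \]

\subsection{Extrapolation}
The entire function
\[ \varepsilon(\zeta)=-\frac1{2\pi i}\sum_{q=1}^T\frac{(1-e^{2\pi i\zeta})^q}q \]
is congruent to $\zeta-j$ modulo $(\zeta-j)^T$ at every integer $j$. It satisfies $|\varepsilon(\zeta)|\leq e^{8TR}$ for $|\zeta|\leq R$. For $z\in\ker\phi$ put
\[ \Phi(\zeta,z)=P'\bigl(\omega(z)+\omega(u)\varepsilon(\zeta),\ \vartheta(\zeta u+z)\bigr). \]
Then for every integer $j$,
\begin{equation}\label{eq:cong}
\Phi(j+\zeta,z)\equiv P'_j(\zeta u+z)\pmod{\zeta^T}.
\end{equation}

Let $|\zeta|\leq R$ and $\|z\|\leq1$. By \eqref{eq:small} and Proposition~\ref{prop:exp}, the first argument of $P'$ has modulus at most $e^{db+c\Theta}$, and the others at most $e^{cQ^{20}}$. Since $D_0b\leq D$ and $d\leq Q$, we get $|\Phi|\leq e^{cTQ}$.

For $q<T$, let $\Phi_q$ be the homogeneous part of $\Phi$ of degree $q$ in $z$. It obeys the same bound. By \eqref{eq:cond} and \eqref{eq:cong}, it vanishes to order $T_0$ at $\zeta=0,\dots,J_0-1$. Apply the maximum principle to $\Phi_q/\prod_{j<J_0}(\zeta-j)^{T_0}$. As $(R/10+J_0)/(R-J_0)<1/e$, the sum $\Phi^*=\sum_{q<T}\Phi_q$ satisfies
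\[ |\Phi^*(\zeta,z)|\leq e^{cTQ-U}\qquad(|\zeta|\leq R/10,\ \|z\|\leq1). \]

Now let $0\leq j<(n+1)J$. By \eqref{eq:cong}, the functions $P'_j(w)$ and $\Phi^*(j+\phi(w),w-\phi(w)u)$ have the same terms of order less than $T$. Substitute $w=z(y)$ with $|y|\leq e^{-cQ}$. By \eqref{eq:local}, Proposition~\ref{prop:exp} and Lemma~\ref{lem:phi}, the numbers $\|w\|$, $|\phi(w)|$ and $\|w-\phi(w)u\|$ are then at most $1$. By Cauchy's inequalities, the coefficients of order less than $T$ of $P'_j(z(y))$ have modulus at most $e^{cTQ-U}$. The same bound holds for $P''$ because $|P''|\leq e^{-U}$, and hence for $P$.

Suppose that $P_j$ has order less than $T$. Take $\psi$ as in Lemma~\ref{lem:jets} for $x=x_j$. Then $\vartheta(ju+z(y))=\chi(y)\psi(y)$ for a unit $\chi$, and $|\chi(0)|=|\vartheta(ju)|\geq e^{-cQ^{20}}$. Let $\alpha\in K^*$ be a non-zero coefficient of lowest order of $P(\omega(z(y)),\psi(y))$. Then $\chi(0)^D\alpha$ is a coefficient of $P_j(z(y))$ of order less than $T$, so
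\[ \log|\alpha|\leq cTQ-TQ^3. \]
On the other hand, $h(x_j)\leq cQ^{21}$ by Lemma~\ref{lem:heights}. Lemma~\ref{lem:jets} gives $h(\alpha)\leq cTQ$, and Liouville's inequality gives
\[ \log|\alpha|\geq-d\,h(\alpha)\geq-cTQ^2. \]
For $C$ large the two estimates are incompatible.

So $P_j$ vanishes to order at least $T$ for all $0\leq j<(n+1)J$. The zero estimate gives an obstruction of level $D_0<D_1$. This contradiction proves Theorem~\ref{thm:sub}.\qed

\section{Relations between Periods}\label{sec:rel}

We now apply Theorem~\ref{thm:sub} to the family $\Mh^n$, which has rank $n^2$. A reduced basis defines an element $\gamma\in\Lambda^n$ with $\|\gamma\|\leq c\Theta$.

\subsection{The Quantitative Period Conjecture}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\sigma_i=\sum_jm_{ij}\gamma_j$ with $m_{ij}\in\Z$. By Propositions~\ref{prop:exp} and~\ref{prop:basis}, $|m_{ij}|\leq e^{b+c\Theta}$. By bilinearity our sum equals $\int_\gamma\omega$, where $\omega$ is the form on $M^n$ with components $\sum_im_{ij}\eta_i$. Its height is at most $c\Theta b$. Theorem~\ref{thm:sub} gives an exact sequence
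\[ 0\to M_1\xrightarrow{\iota}M^n\xrightarrow{p}M_2\to0 \]
with $\gamma=\iota_*\gamma'$ and $\omega=p^*\omega'$. By functoriality, $\int_\gamma\omega=\int_{\gamma'}\iota^*p^*\omega'=0$.
\end{proof}

\subsection{Minimal Submotives}
The next result extends the period theorem of \cite{MW} to $1$-motives.

\begin{prop}\label{prop:period}
Let $u\in\Lambda$, and let $M_u\subset M$ be the smallest submotive with $u\in V(M_u)$. Then $M_u$ is defined over $K'=K(A[3])$, and
\[ \vol(M_u)\leq c\,(\Theta+\|u\|)^{20n+11}. \]
\end{prop}
\begin{proof}
We have $[K':K]\leq c$. All endomorphisms of $A$ are defined over $K'$ by \cite{Si}, hence so are all abelian subvarieties. A submotive is determined by its graded pieces, because $\gr^W$ is faithful and exact. So all submotives are defined over $K'$.

Let $\mathcal V$ be the volume bound of Theorem~\ref{thm:sub} over $K'$. Only finitely many submotives $M_1\supsetneq M_u$ have volume at most $\mathcal V$. For each of them, the forms on $M/M_1$ make up a proper subspace of the forms on $M/M_u$. Choose a form $\omega$ on $M/M_u$ over $K'$ outside these subspaces. As $\omega(u)=0$, Theorem~\ref{thm:sub} applies whatever the height of $\omega$ is. The submotive which it produces must be $M_u$.
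\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
By Theorem~\ref{thm:sub}, a form over $\Qbar$ which kills $\gamma$ vanishes on $V(M_\gamma)$. This describes the relations. Part (1) is Proposition~\ref{prop:period} for $M^n$.

For (2), call a quantity \emph{moderate} if it is at most $c\Theta^\kappa$ with $\kappa$ depending only on $n$. Let $H\subset(M^n)^\natural$ be the connected subgroup with Lie algebra $V(M_\gamma)_\C$. Its degree $\delta$ is moderate by (1) and Lemma~\ref{lem:deg}. By (1), \eqref{eq:reduced} and Minkowski's theorem, $\Lambda^n\cap V(M_\gamma)$ has a basis $\lambda_i$ of moderate norm. Let $q$ be the least power of $2$ exceeding $c\delta^{n^2+1}$, and put
\[ \Sigma=H[q]\cup\bigcup_i\{\exp(j\lambda_i):0\leq j<q\}. \]
This set has at least $q$ classes modulo any proper connected subgroup $H''$ of $H$. If $H/H''$ is a vector group, this holds because the $\lambda_i$ span $\Lie H$. Otherwise the torsion points suffice. By the zero estimate \cite{Ph} on $H$, without multiplicities, a homogeneous polynomial of degree $\delta$ which vanishes at all sums of $n^2$ elements of $\Sigma$ vanishes on $H$.

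If $x$ is such a sum, then $qx$ is the exponential of a lattice vector of moderate norm. So $h(x)$ is moderate by Lemma~\ref{lem:heights}. The evaluations at these points span the annihilator $\mathcal S$ of the ideal of $\bar H$ in degree $\delta$. As $\dim\mathcal S\leq\delta^{n^2+1}+n^2$, the subspace $\mathcal S$ has moderate logarithmic height.

Generic cones over $\bar H$ have degree $\delta$ and cut it out scheme-theoretically at the smooth point $0$. Hence a tangent vector $v$ of $\Pe^N$ at the origin lies in $\Lie H$ if and only if the functional $P\mapsto d(P/X_0^\delta)(v)$ lies in $\mathcal S$. This identifies $\Lie H$ with the intersection of $\mathcal S$ and a coordinate subspace. The height of an intersection is at most the sum of the heights \cite{SV}, and passing to the coordinates $\omega_j$ costs $O(\Theta)$. So $\Lie H$ has moderate height, and so has its annihilator, the space of relations. Its echelon basis has the required properties.
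\end{proof}

\subsection{Optimality}

\begin{ex}\label{ex:optimal}
Fix distinct primes $p_1,\dots,p_{k-1}$, put $p_0=p_k=1$, and let $\alpha_i=p_ip_{i-1}^{-q}$ for $1\leq i\leq k$ and a large integer $q$. By Baker's theorem, the $\Qbar$-linear relations between $1$, $2\pi i$ and the real numbers $\log\alpha_i$ are the multiples of
\[ \sum_{i=1}^kq^{k-i}\log\alpha_i=0. \]
Take $k=r^2$ and arrange the $\alpha_i$ in a square matrix. This defines a motive $M=[\Z^r\to\Gm^r]$ of rank $n=2r$ in a fixed family, with $\Theta=O(q)$. The basis with period matrix
\[ \begin{pmatrix}2\pi i\cdot1_r&(\log\alpha_i)\\0&1_r\end{pmatrix} \]
is reduced. The weight $-2$ lattice of $M_\gamma$ is the orthogonal sum of $\Z\cdot1_r$ and the lattice of integer vectors orthogonal to $(q^{k-1},\dots,q,1)$. Hence
\[ \vol(M_\gamma)\geq q^{n^2/4-1}. \]
In the same way, $k=n-1$ gives a motive $[\Z\to\Gm^{n-1}]$ and a vector $u$ with $\|u\|=O(q)$ and $\vol(M_u)\geq q^{n-2}$. So the exponents in our volume bounds are optimal up to an absolute factor.
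\end{ex}

\section{Applications}\label{sec:app}

By Deligne's equivalence \cite[\S10.1]{De}, morphisms and submotives over $\C$ are those of the mixed Hodge structures. By rigidity of semi-abelian varieties, they are defined over any algebraically closed field of definition.

\subsection{Isogeny Estimates}

\begin{proof}[Proof of Corollary~\ref{cor:isog}]
The motive $M\times M'$ is a fibre of a family of rank $2n$ over $S\times S$. The union $\gamma$ of reduced bases of the factors is reduced. Let $\mathcal E$ be the algebra of $2n\times2n$ matrices spanned by the rational points of the Mumford--Tate group of $M\times M'$. The smallest Hodge substructure containing $\gamma$ is $\mathcal E\gamma$. By Theorem~\ref{thm:size} and \eqref{eq:reduced}, the integer matrices in $\mathcal E$ form a lattice of Euclidean covolume at most
\[ c\,\Theta^{4n^2}\,\Theta^{80n^2+11}\leq c\,\Theta^{95n^2}. \]
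By Minkowski's theorem it has a basis whose entries obey the same bound.

The group $\Hom(M,M')$ consists of the integer $n\times n$ matrices which intertwine the two actions of this basis. It is defined by at most $n^2$ of the resulting linear equations. So its covolume is at most $c\Theta^{95n^4}$, and Minkowski's theorem gives the first claim.

If $M$ and $M'$ are isogenous, the determinant is a non-zero polynomial of degree $n$ on $\Hom(M,M')$. It is non-zero at some combination of our basis with coefficients in $\{0,\dots,n\}$. This combination is the required isogeny.
\end{proof}

\begin{rem}
For abelian varieties the height of one of the two objects suffices. Here both heights are needed, and so is the degree of the field. Indeed, every isogeny from the Kummer motive of $2$ to that of $2^q$ or of $2^{1/q}$ has degree at least $q$.
\end{rem}

\subsection{Transcendental Base Fields}
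The numbers $\theta_\rho$ are a variant of von Neumann's algebraically independent family \cite{vN}.

\begin{proof}[Proof of Corollary~\ref{cor:field}]
Fix $\rho_1<\dots<\rho_m$. Let $\theta=(\theta_{\rho_1},\dots,\theta_{\rho_m})$, and let $\theta^{(i)}\in\Q^m$ be its $i$th partial sum. Then $h(\theta^{(i)})=O(i\,2^{i!})$ and $|\theta-\theta^{(i)}|\leq2\cdot2^{-2^{(i+1)!}}$. So for every $\kappa$,
\begin{equation}\label{eq:liou}
|\theta-\theta^{(i)}|\leq\exp\bigl(-(2+h(\theta^{(i)}))^\kappa\bigr)\qquad\text{for large }i.
\end{equation}
The coordinates of $\theta-\theta^{(i)}$ are positive, and each is eventually smaller than any fixed power of the preceding one. It follows that a non-zero holomorphic germ at $\theta$ does not vanish at $\theta^{(i)}$ for large $i$. Indeed, its value is bounded below by a power of the last coordinate: factor out the largest power of the last variable and use induction on $m$. By \eqref{eq:liou} and Liouville's inequality, a rational polynomial vanishing at $\theta$ vanishes at $\theta^{(i)}$ for large $i$. This proves algebraic independence.

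By taking direct sums, it suffices to explain a single relation $\omega(u)=0$ on a $1$-motive $M$ over $k$. For suitable $\rho_j$, the pair $(M,\omega)$ is the fibre of a family over a variety $S$ which is \'etale over $\A^m$, at a point above $\theta$. Identify a neighbourhood of this point with a small closed polydisc $\Delta$ centred at $\theta$, and trivialise $\Lambda$ over $\Delta$. The Hodge norms are uniformly equivalent on $\Delta$. Rational points of $\Delta$ give points of $S$ of bounded degree and comparable height.

By \eqref{eq:liou} and Theorem~\ref{thm:sub}, the holomorphic function $s\mapsto\omega_s(u)$ vanishes at $\theta^{(i)}$ for large $i$. So it vanishes identically. For a large integer $B$, apply Theorem~\ref{thm:sub} at each of the $\gg B^m$ points of $\Delta\cap B^{-1}\Z^m$. At each point we get a subspace $V_1\subset V$ containing $u$, of volume $(\log B)^{O(1)}$, which is a Hodge substructure there and is killed by $\omega_s$. There are only $(\log B)^{O(1)}$ subspaces of this size. So one of them serves for at least $B^{m-1/2}$ points.

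For fixed $V_1$, the two conditions define a closed analytic subset of $\Delta$. Indeed, $V_1$ is a Hodge substructure at $s$ if and only if
\[ \dim(V_{1,\C}\cap F^0_s)\geq\dim\gr_0^WV_1+\tfrac12\dim\gr^W_{-1}V_1. \]
As $V_1$ varies, these subsets belong to one family definable in the o-minimal structure $\R_{\mathrm{an}}$. Those different from $\Delta$ meet $\R^m$ in dimension less than $m$. By cell decomposition they contain $O(B^{m-1})$ points of our grid, uniformly in $V_1$. For large $B$, the subspace found above therefore serves on all of $\Delta$. At $\theta$ it defines a submotive $M_1\subset M$ over $k$ with $u\in V(M_1)$ and $\omega|_{V(M_1)}=0$. The relation follows by functoriality.
\end{proof}

\end{document}
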